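\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Conjecture}{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\av}{\mathbf{a}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title{Half-Integral Weight Eisenstein Series and QUE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\em Abstract:} We prove Quantum Unique Ergodicity for the Eisenstein series of weight $1/2$ on $\Gamma_0(4)\backslash\HH$. This was conjectured by Petridis, Raulf and Risager, who deduced it from an unproved subconvexity bound for double Dirichlet series. Our proof is unconditional. Following Brooks \cite{Br}, we regard superpositions of Eisenstein series as joint quasimodes; measure rigidity then identifies their limits, and the off-diagonal Maass--Selberg relations give the mass. As an application, we evaluate the second moment, with and without a shift, of the quadratic $L$-values that occur as Fourier coefficients, at height comparable to the discriminant.

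\section{Introduction}

Let $M=\Gamma\backslash\HH$ be a hyperbolic surface of finite area. The Quantum Unique Ergodicity (QUE) problem of Rudnick and Sarnak \cite{RS} asks whether Laplace eigenfunctions of large eigenvalue spread out evenly over $M$. For Hecke--Maass cusp forms on congruence surfaces this was proved by Lindenstrauss \cite{Lin} and Soundararajan \cite{So}. For the Eisenstein series of the modular surface it is due to Luo--Sarnak \cite{LS} and, in phase space, to Jakobson \cite{Jak}. They unfold the inner product of $|E|^2$ with a cusp form into a product of $L$-functions, and then apply subconvexity. Later extensions, for example to Bianchi groups \cite{KL} and to degenerate series on $GL(n)$ \cite{Zh}, follow the same plan.

In half-integral weight this plan meets an obstacle. From now on $\Gamma=\Gamma_0(4)$, so that $M$ has area $2\pi$ for the measure $d\mu=y^{-2}dxdy$. Put $\theta(z)=\sum_{n\in\Z}e(n^2z)$ and $j(\gamma,z)=\theta(\gamma z)/\theta(z)$. The {\bf Eisenstein series of weight $1/2$} is the continuation of
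$$E(z,s)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\frac{|j(\gamma,z)|}{j(\gamma,z)}\,Im(\gamma z)^s,$$
where $\Gamma_\infty$ is the stabilizer of $\infty$. Its Fourier coefficients are values of quadratic Dirichlet $L$-functions, and unfolding no longer gives an Euler product. Petridis, Raulf and Risager analyzed the double Dirichlet series that appear instead, and showed that a subconvex bound for them would imply the following.

\begin{Conjecture}[\cite{PRR}]\label{conj}
For compact Jordan measurable sets $A,B\subset M$ with $\mu(B)>0$,
$$\frac{\int_A|E(z,\frac12+ir)|^2d\mu}{\int_B|E(z,\frac12+ir)|^2d\mu}\longrightarrow\frac{\mu(A)}{\mu(B)}\qquad(|r|\to\infty).$$
\end{Conjecture}

To our knowledge both the subconvex bound and the conjecture have remained open. The corresponding question for cusp forms of half-integral weight was treated by Lester and Radziwi\l\l\ \cite{LR} under the Generalized Riemann Hypothesis.

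\vspace{.2in}

Our main results are as follows.

\begin{Theorem}\label{QUE}
Conjecture~\ref{conj} is true. More precisely, for every $f\in C_c(M)$,
$$\int_M f(z)\,|E(z,\tfrac12+ir)|^2d\mu=\frac{2}{\pi}\log|r|\left(\int_Mf\,d\mu+o(1)\right).$$
\end{Theorem}

This is a special case of a statement about off-diagonal matrix coefficients in phase space. Let $X=\Gamma\backslash SL(2,\R)=S^*M$, with Haar measure $dg$ of total mass $2\pi$. For $\ell\in\frac12+2\Z$, let $E_\ell(r)$ be the Eisenstein series of weight $\ell$ at $s=\frac12+ir$, lifted to the metaplectic group as in section~\ref{expansions}. The products $E_\ell(r')\overline{E_m(r'')}$ are functions on $X$.

\begin{Theorem}[Off-diagonal QUE]\label{offdiag}
Fix $\ell,m\in\frac12+2\Z$, a function $f\in C_c(X)$, and a function $\omega(r)\to0$. Then, as $|r|\to\infty$ and uniformly for $|r'-r|,|r''-r|\le\omega(r)$,
$$\int_XfE_\ell(r')\overline{E_m(r'')}\,dg=\frac{\delta_{\ell,m}}{2\pi}\int_Xf\,dg\cdot\int_0^{4\log|r|}e^{-i(r'-r'')t}dt+o(\log|r|).$$
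\end{Theorem}

Integrating over $r'$ and $r''$ gives the quantum limits of Eisenstein quasimodes.

\begin{Corollary}\label{quasimodes}
Let $r_j\to\infty$, and let $h_j$ be functions with $\|h_j\|_1\le1$, supported in intervals that shrink to $0$. Put $E_{h_j}=\int h_j(v)E(\cdot,\frac12+i(r_j+v))dv$ and $\widehat{h_j}(t)=\int h_j(v)e^{-ivt}dv$. Then for $f\in C_c(M)$,
$$\int_Mf|E_{h_j}|^2d\mu=\frac1{2\pi}\int_Mf\,d\mu\cdot\int_0^{4\log r_j}|\widehat{h_j}(t)|^2dt+o(\log r_j).$$
\end{Corollary}

There is also an arithmetic consequence. The $n$-th Fourier coefficient of $E(z,s)$ is governed by
\begin{equation}\label{D}
D(n,s)=\sum_{\substack{c>0\\4\mid c}}c^{-2s}\sum_{d\in(\Z/c\Z)^\times}\epsilon_d\leg{c}{d}e\left(\frac{nd}{c}\right),
\end{equation}
where $\epsilon_d=1$ or $i$ according as $d\equiv1$ or $3 \pmod 4$. Write $D_r(n)$ for its continuation to $s=\frac12+ir$. For $n\ne0$, let $\chi$ be the primitive character attached to $\Q(\sqrt n)$. Shimura's evaluation of (\ref{D}) (see \cite{Sh2,PRR}) gives
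\begin{equation}\label{DL}
D_r(n)=\frac{L(\frac12+2ir,\chi)}{\zeta(1+4ir)}\,P_r(n),
\end{equation}
with an explicit finite Euler product $P_r(n)\ll_\epsilon|n|^\epsilon$.

\begin{Theorem}\label{moment}
Fix $q\in\Z$ and $W\in C_c(\R)$. As $r\to\infty$,
$$\sum_{n\ne0,-q}D_r(n)\overline{D_r(n+q)}\,W\left(\frac nr\right)=\frac2{\pi^2}\,r\log r\left(\delta_{q,0}\int_\R W+o(1)\right).$$
\end{Theorem}

In this range Heath-Brown's quadratic large sieve \cite{HB} bounds the sum by $O(r^{1+\epsilon})$. We know of no earlier asymptotic formula.

\vspace{.2in}

The idea of the proof comes from Brooks \cite{Br}, who obtained the analogues of Theorem~\ref{offdiag} and Corollary~\ref{quasimodes} in weight $0$ by the method of Luo--Sarnak. In interpreting his results he made two observations. First, the Hecke eigenvalues of an Eisenstein series are continuous in $r$. Superpositions over a short window are therefore joint quasimodes, in the sense of Brooks--Lindenstrauss \cite{BrL}, and measure rigidity accounts for their equidistribution. Second, rigidity says nothing about the size of the limit, which is governed by the phase of the off-diagonal terms.

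We use these two observations as the proof itself, in a case where the $L$-function method is not available. The link between them is a bound showing that the mass measured by the Maass--Selberg relations does not hide in the cusps. For this we adapt Soundararajan's argument \cite{So}, which has also been carried over to non-multiplicative coefficients by de Faveri and Shem-Tov \cite{dFS}. The microlocal lift follows Zelditch \cite{Ze} and Wolpert \cite{Wo}, and the recurrence argument follows \cite{Lin}. The entropy bound follows Bourgain--Lindenstrauss \cite{BL} and Silberman--Venkatesh \cite{SV}.

The time $4\log|r|$ comes from the following fact. Put
$$\xi(s)=\pi^{-s/2}\Gamma(\tfrac s2)\zeta(s),\qquad\Xi(s)=\frac{\xi(4s-2)}{\xi(4s-1)},$$
and write throughout $\tau=4\log|r|$ and $\delta=r'-r''$.

\begin{Lemma}\label{phase}
If $|r|$ is large and $|r'-r|,|r''-r|\le1$, then
$$\Xi(\tfrac12+ir')\overline{\Xi(\tfrac12+ir'')}=e^{-i\delta\tau}+O\left(|\delta|\frac{\tau}{\log\tau}\right).$$
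\end{Lemma}

\begin{proof}
The functional equation gives $\Xi(\frac12+ir)=e^{-i\alpha(r)}$ with $\alpha(r)=2\arg\xi(1+4ir)$. Thus $\alpha'(r)=8\,Re\frac{\xi'}{\xi}(1+4ir)$. By Stirling's formula and the bound $\frac{\zeta'}{\zeta}(1+it)\ll\log|t|/\log\log|t|$ \cite[Theorem 5.17]{Ti}, this is $\tau+O(\tau/\log\tau)$.
\end{proof}

\section{Fourier Expansions}\label{expansions}

\subsection{Eisenstein series}

Let $\tilde G$ be the group of pairs $(g,J)$, where $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL(2,\R)$ and $J$ is a holomorphic square root of $cz+d$. Let $\tilde K$ be the preimage of $K=SO(2)$. Let $\n(x)$ and $\av(y)$ be the lifts, with $J>0$, of the upper triangular matrices with positive diagonal that act by $z\mapsto z+x$ and $z\mapsto yz$. The map $\gamma\mapsto\gamma^*=(\gamma,j(\gamma,\cdot))$ embeds $\Gamma_1(4)$ in $\tilde G$, and $\Gamma=\pm\Gamma_1(4)$. For $\ell\in\frac12+2\Z$ put
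$$f_{\ell,s}(g,J)=Im(g\cdot i)^s\left(\frac{J(i)}{|J(i)|}\right)^{-2\ell},\qquad E_\ell(g,s)=\sum_{\gamma\in\n(\Z)\backslash\Gamma_1(4)}f_{\ell,s}(\gamma^*g).$$
Then $E(x+iy,s)=E_{1/2}(\n(x)\av(y),s)$. All the $E_\ell$ have the same unitary central character, so their products with one another's conjugates descend to $X$. We write $E_\ell(r)=E_\ell(\cdot,\frac12+ir)$.

The raising and lowering operators $R$ and $L=\overline R$ are left-invariant vector fields, and $R+L$ generates the geodesic flow, i.e. the action of the diagonal group $A$. Applying them termwise gives
\begin{equation}\label{raise}
RE_\ell=(s+\tfrac\ell2)E_{\ell+2},\qquad LE_\ell=(s-\tfrac\ell2)E_{\ell-2}.
\end{equation}

For $n\neq0$, the Bruhat decomposition gives the $n$-th Fourier coefficient of $E_\ell$ at $\infty$ as
\begin{equation}\label{Jacquet}
D(n,s)\int_\R f_{\ell,s}(\mathbf w\n(x)g)e(-nx)dx,\qquad\mathbf w=\left(\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right),\sqrt z\right).
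\end{equation}
The surface has three cusps, $\infty$, $0$ and $\frac12$. In the usual scaled coordinates, the constant term of $E_\ell$ is $y^s+\Phi_{\ell,\infty}(s)y^{1-s}$ at $\infty$ and $\Phi_{\ell,0}(s)y^{1-s}$ at $0$. There is none at $\frac12$. For $\ell=\frac12$, the vector $\Phi_\ell=(\Phi_{\ell,\infty},\Phi_{\ell,0})$ is \cite[\S2]{PRR}
\begin{equation}\label{scattering}
\Phi_{1/2}(s)=\frac{\Xi(s)}{1-2^{1-4s}}\Big(2^{1-4s},\ c_0\,2^{\frac12-2s}(1-2^{2-4s})\Big),
\end{equation}
where $c_0$ is a constant of modulus one. On the critical line the factor multiplying $\Xi$ is a unit vector with bounded derivative. By (\ref{raise}),
\begin{equation}\label{weights}
\Phi_{\ell+2}(s)=\frac{1-s+\ell/2}{s+\ell/2}\,\Phi_\ell(s).
\end{equation}

\subsection{Hecke operators}

Let $p\equiv1\pmod 4$ be prime. On functions $\phi$ on $\tilde G$ that are left-invariant under $\n(4\Z)$, define
\begin{align*}
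U\phi(g)&=p^{-1}\sum_{b\bmod p^2}\phi(\av(p^{-2})\n(4b)g),&V\phi(g)&=p^{-1}\phi(\av(p^2)g),\\
C\phi(g)&=p^{-1/2}\sum_{b\bmod p}\leg bp\phi(\n(\tfrac{4b}p)g),&\Pi\phi(g)&=p^{-1}\sum_{b\bmod p}\phi(\n(\tfrac{4b}p)g),
\end{align*}
and put $T=U+p^{-1/2}C+V$. Expand $\phi=\sum\phi_n$, with $\phi_n(\n(x)g)=e(nx/4)\phi_n(g)$. Then $C$ multiplies $\phi_n$ by $\leg np$, and $\Pi$ retains the terms with $p\mid n$. The operator $U$ sees only the terms with $p^2\mid n$, and $V$ produces only such terms. Hence
\begin{equation}\label{relations}
UV=1,\qquad UC=CV=\Pi C=0,\qquad C^2+\Pi=1.
\end{equation}
Consider functions that change sign under $(I,-1)$ and are left-invariant under $\Gamma_1(4)^*$, or under $\Gamma(4)^*$. By Shimura's list of coset representatives \cite[proof of Theorem 1.7]{Sh1}, $pT$ acts on either space as the Hecke operator of the double coset of $\av(p^{-2})$. (For $\Gamma(4)$, the substitution $z\mapsto4z$ leads to his level $16$.)

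\begin{Lemma}\label{eigen}
We have $TE_\ell(r)=\lambda E_\ell(r)$, where $\lambda=\lambda(p,r)=2\cos(2r\log p)$. If $\sigma\in\tilde G$ lies over $SL(2,\Z)$, then $g\mapsto E_\ell(\sigma g,\frac12+ir)$ is an eigenfunction of $T$ with eigenvalue $\pm\lambda$.
\end{Lemma}

\begin{proof}
The span of $\theta(z)$ and $\theta(z/4)$ is stable under the weight $\frac12$ action of all such $\sigma$. The group $\Gamma(4)^*$ consists of the elements over $\Gamma(4)$ that fix this span pointwise, so $\sigma$ normalizes it. Next, the matrices in $SL(2,\Z[1/p])$ that have denominator $p$ and are congruent to $I$ modulo $4$ form a single $\Gamma(4)$ double coset. Conjugation by $\sigma$ preserves this set. It therefore sends the double coset of $\av(p^{-2})$ to itself or to its product with $(I,-1)$. So $T$ commutes with left translation by $\sigma$, up to sign.

It follows that $TE_\ell$, like $E_\ell$, has no $y^s$ term at the cusps $0$ and $\frac12$. At $\infty$, the operator $T$ multiplies this term by $p^{2s-1}+p^{1-2s}$. For large $Re(s)$ these terms determine an Eisenstein series, and the lemma follows by continuation.
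\end{proof}

Let $\Delta$ be the group of matrices in $SL(2,\Q)$ with odd denominator whose lower left entry is $0$ modulo $4$. For $\eta\in\Delta$, let $\den\eta$ be the least positive integer $d$ with $d\eta$ integral. The cosets in $\Gamma\backslash\Delta$ with $\den\eta=p^k$ correspond to the vertices at distance $2k$ from the origin in the $(p+1)$-regular tree. For $k\ge1$ there are $(p+1)p^{2k-1}$ of them. Define operators $T_k$ by
$$\sum_{k\ge0}T_kx^k=(1-x^2/p)(1-xT+x^2)^{-1},$$
and let $\lambda_k=\lambda_k(p,r)$ be the eigenvalue of $T_k$ on $E_\ell(r)$.

\begin{Lemma}\label{kernel}
If $\phi$ is left-invariant under $\n(\Z)$ and $|\phi|$ descends to $X$, then
$$|T_k\phi(g)|\le2p^{-k}\sum_{\eta\in\Gamma\backslash\Delta,\ \den\eta\mid p^k}|\phi(\eta g)|.$$
Moreover, $\max(|\lambda_k|,|\lambda_{k+1}|)\ge2/5$ for every $k\ge1$.
\end{Lemma}

\begin{proof}
We factor the Hecke polynomial, in the manner of Andrianov. By (\ref{relations}),
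$$1-xT+x^2=(1-xU)(1-xp^{-1/2}C)(1-xV),$$
and therefore
$$\sum_kT_kx^k=(1-xV)^{-1}\left(1+xp^{-1/2}C-x^2p^{-1}\Pi\right)(1-xU)^{-1}.$$
So $T_k$ is the sum of the words $V^aU^b$ with $a+b=k$, the words $p^{-1/2}V^aCU^b$ with $a+b=k-1$, and the words $-p^{-1}V^a\Pi U^b$ with $a+b=k-2$. Each word is a sum of translations, with coefficients of modulus at most $p^{-k}$. The translating matrices are upper triangular, have diagonal $(p^{a-b},p^{b-a})$ and denominator dividing $p^k$, and lie in distinct cosets. At most two words have the same value of $a-b$. This proves the first claim.

We have $\lambda_1=\lambda$, $\lambda_2=\lambda^2-1-p^{-1}$, and $\lambda_{k+2}=\lambda\lambda_{k+1}-\lambda_k$ for $k\ge1$. Hence the quantity $\lambda_k^2-\lambda\lambda_k\lambda_{k+1}+\lambda_{k+1}^2$ is the same for all $k\ge1$. Its value is $(1+p^{-1})^2-\lambda^2/p\ge(1-p^{-1})^2\ge16/25$, and it is at most $4\max(\lambda_k^2,\lambda_{k+1}^2)$.
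\end{proof}

\section{The Mass of the Limit Measures}

For $Y\ge2$, let $\Lambda^YE_\ell$ be the result of removing the constant terms of $E_\ell$ above height $Y$ in each cusp. Let $M_Y\subset M$ be the compact part lying below height $Y$ in all three cusps.

\subsection{Constant Terms --- The Main Term}

\begin{Proposition}\label{MS}
If $|r|$ is large and $|r'-r|,|r''-r|\le1$, then
$$\langle\Lambda^YE_\ell(r'),\Lambda^YE_\ell(r'')\rangle=\int_0^\tau e^{-i\delta t}dt+O\left(\frac\tau{\log\tau}+\log Y+\log(2+|\ell|)\right).$$
\end{Proposition}

\begin{proof}
The Maass--Selberg relation in weight $\ell$ \cite{Roe} states that the left side equals
$$\frac{Y^{i\delta}-\langle\Phi_\ell(\frac12+ir'),\Phi_\ell(\frac12+ir'')\rangle Y^{-i\delta}}{i\delta}+O(|r|^{-1}),$$
with the limiting value understood when $\delta=0$. On the critical line the factor in (\ref{weights}) has modulus one, and its derivative is $O((1+|\ell|)^{-1})$. So (\ref{scattering}) and Lemma~\ref{phase} show that the inner product in the numerator is
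$$e^{-i\delta\tau}+O\left(|\delta|\left(\frac{\tau}{\log\tau}+\log(2+|\ell|)\right)\right).$$
Finally, $Y^{\pm i\delta}=1+O(|\delta|\log Y)$.
\end{proof}

In particular, for every compact $\Omega\subset X$,
\begin{equation}\label{local}
\int_\Omega|E_\ell(r)|^2dg\ll_\Omega\tau+\log(2+|\ell|).
\end{equation}

\subsection{Non-constant Terms --- Estimating the Error}

Proposition~\ref{MS} counts the non-constant terms at all heights. We must show that little of their mass lies high in the cusps. The tool is a variant of Soundararajan's inequality \cite{So}.

\begin{Lemma}\label{mult}
Let $F\ge0$ be a multiplicative function with $F(p^k)\le4(k+1)^2$ for all prime powers. Suppose that $\max(F(p),F(p^2))\ge1/16$ for all $p\equiv1\pmod4$. Then $H(x)=\sum_{m\le x}F(m)$ satisfies
$$H(x/y)\ll y^{-1/4}H(x)\qquad(x,y\ge1),$$
with an absolute implied constant.
\end{Lemma}

\begin{proof}
Fix $x$. It suffices to treat a value $y\ge1$ that maximizes $y^{1/4}H(x/y)$, and we may assume that this $y$ is large. With $x_0=x/y$, maximality gives
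\begin{equation}\label{record}
H(x_0/u)\le u^{-1/4}H(x_0)\qquad(u\ge1).
\end{equation}
Put $P=\sqrt y/2$. For some $e\in\{1,2\}$ there is a set $\mathcal P$ of $J\gg P/\log P$ primes in $(P,2P]$, all with $F(p^e)\ge1/16$. Let $N(m)$ count the $p\in\mathcal P$ dividing $m$, and let $N_e(m)$ count those with $p^e\,\|\,m$. By (\ref{record}),
\begin{align*}
\sum_{m\le x_0}F(m)N(m)&\le\sum_{p\in\mathcal P}\sum_{k\ge1}F(p^k)H(x_0/p^k)\ll JP^{-1/4}H(x_0),\\
\sum_{m\le x_0}F(m)N_e(m)&\le\sum_{p\in\mathcal P}F(p^e)H(x_0/p^e)\ll JP^{-e/4}H(x_0).
\end{align*}
So at least half of $H(x_0)$ comes from those $m$ with $N(m)\le J/2$ and $N_e(m)\le J_0$. Here $J_0$ is a suitable constant multiple of $JP^{-e/4}$, and $J_0\ge2$.

Put $k=2/e$. Multiply each such $m$ by the $e$-th powers of $k$ distinct primes of $\mathcal P$ that do not divide it. There are $\gg J^k$ ways to do so. Each product $m'$ satisfies $m'\le4P^2x_0=x$ and $F(m')\ge16^{-k}F(m)$. Since $N_e(m')\le J_0+k$, a given $m'$ arises at most $(J_0+k)^k$ times. Hence
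$$H(x)\gg(J/J_0)^kH(x_0)\gg P^{1/2}H(x_0)\gg y^{1/4}H(x/y).\qedhere$$
\end{proof}

\begin{Proposition}\label{tail}
For large $|r|$ and all $Y\ge2$,
$$\int_{M\setminus M_Y}|\Lambda^YE_{1/2}(r)|^2d\mu\ll Y^{-1/8}\tau.$$
\end{Proposition}

\begin{proof}
Let $\sigma\in\tilde G$ lie over $SL(2,\Z)$. The non-constant part of $E_{1/2}(\sigma\n(x)\av(y),\frac12+ir)$ has the form
$$\sum_{n\ne0}\frac{b(n)}{\sqrt{|n|}}\,W_{\operatorname{sgn}(n)/4,\,ir}(\pi|n|y)\,e(nx/4).$$
By Lemma~\ref{eigen}, for each $p\equiv1\pmod4$ there is $\lambda\in[-2,2]$ with
$$b(p^2n)+\leg npp^{-1/2}b(n)+b(n/p^2)=\lambda b(n),$$
where $b$ vanishes at non-integers.

Write $n=n_0m^2$, where $m$ is composed of primes $p\equiv1\pmod4$ and $n_0$ is divisible by the square of no such prime. Then $b(n)=b(n_0)\varrho(m)$, where $\varrho$ is multiplicative and
$$\sum_k\varrho(p^k)x^k=\frac{1-\leg{n_0}pp^{-1/2}x}{1-\lambda x+x^2}.$$
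Thus $|\varrho(p^k)|\le2(k+1)$. Since $\varrho(p^2)=\lambda\varrho(p)-1$, one of $|\varrho(p)|$ and $|\varrho(p^2)|$ is at least $1/4$. Set $\varrho(p^k)=0$ at the other primes, apply Lemma~\ref{mult} to $\varrho^2$, and sum over $n_0$. This shows that $S_\pm(x)=\sum_{0<\pm n\le x}|b(n)|^2$ satisfies
$$S_\pm(x/Y)\ll Y^{-1/8}S_\pm(x).$$

By Parseval, the mass of the non-constant part in the strip $0\le x\le4$, $y>Y$ is
$$I(Y)=4\sum_\pm\int_0^\infty S_\pm(u/Y)\,|W_{\pm1/4,\,ir}(\pi u)|^2\frac{du}{u^2}.$$
Hence $I(Y)\ll Y^{-1/8}I(1)$. The strip above height $1$ maps to $M$ with bounded multiplicity, and truncation does not alter the non-constant terms there. So $I(1)\ll\|\Lambda^2E_{1/2}(r)\|^2\ll\tau$ by Proposition~\ref{MS}. It remains to take one $\sigma$ for each cusp.
\end{proof}

\section{Equidistribution of the Limit Measures}

Take any sequence with $|r|\to\infty$ and $r',r''=r+o(1)$; we suppress its index. By (\ref{local}), we may pass to a subsequence along which all the measures
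$$\tau^{-1}E_\ell(r_1)\overline{E_m(r_2)}\,dg\qquad(r_1,r_2\in\{r',r''\})$$
converge weak-*. We may also assume that $\tau^{-1}\int_0^\tau e^{-i\delta t}dt$ tends to a limit $\kappa$. Fix $c',c''\in\mathbb C$ and put
$$\phi_\ell=\tau^{-1/2}\big(c'E_\ell(r')+c''E_\ell(r'')\big),\qquad\mathfrak m=|c'|^2+|c''|^2+2Re(c'\overline{c''}\kappa).$$

Let $\beta_0$ be the limit of $|\phi_{1/2}|^2dg$, viewed also as a measure on $M$. For fixed $Y$, Proposition~\ref{MS} gives $\|\Lambda^Y\phi_{1/2}\|^2\to\mathfrak m$. Together with Proposition~\ref{tail}, this shows that
$$\beta_0(\operatorname{int}M_Y)\le\mathfrak m\le\beta_0(M_Y)+O(Y^{-1/8}).$$
Letting $Y\to\infty$, we obtain
\begin{equation}\label{mass}
\beta_0(M)=\mathfrak m.
\end{equation}

\subsection{The microlocal lift}

\begin{Proposition}\label{lift}
The limit of $\phi_\ell\overline{\phi_m}\,dg$ depends only on $\ell-m$; call it $\beta_{\ell-m}$. There is a positive $A$-invariant measure $\nu$ on $X$, of total mass $\mathfrak m$, whose $K$-Fourier components are the $\beta_k$. It is the weak-* limit of $|\psi|^2dg$ for a sequence of functions $\psi$ such that
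\begin{equation}\label{joint}
T_k\psi-\lambda_k(p,r')\psi\to0\quad\text{in }L^2_{loc}
\end{equation}
for every $k$ and every prime $p\equiv1\pmod4$.
\end{Proposition}

\begin{proof}
Let $r_1,r_2\in\{r',r''\}$, write $s_i=\frac12+ir_i$, and for $f\in C_c^\infty(X)$ put
$$B_{\ell,m}(f)=\tau^{-1}\int_XfE_\ell(r_1)\overline{E_m(r_2)}\,dg.$$
These numbers are bounded, by (\ref{local}). Integration by parts and (\ref{raise}) give
\begin{align*}
B_{\ell,m}(Rf)+(s_1+\tfrac\ell2)B_{\ell+2,m}(f)+(\bar s_2-\tfrac m2)B_{\ell,m-2}(f)&=0,\\
B_{\ell+2,m-2}(Lf)+(s_1-\tfrac\ell2-1)B_{\ell,m-2}(f)+(\bar s_2+\tfrac m2-1)B_{\ell+2,m}(f)&=0.
\end{align*}
The first equation shows that $B_{\ell+2,m}(f)-B_{\ell,m-2}(f)=O(1/|r|)$. This proves the first assertion. Adding the two equations, we find
\begin{align*}
B_{\ell,m}(Rf)+B_{\ell+2,m-2}(Lf)={}&-i(r_1-r_2)(B_{\ell+2,m}+B_{\ell,m-2})(f)\\
&-\tfrac{\ell+m}2(B_{\ell+2,m}-B_{\ell,m-2})(f).
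\end{align*}
The right side tends to $0$. Hence
\begin{equation}\label{invariance}
\beta_k(Rf)+\beta_{k+4}(Lf)=0\qquad(k\in2\Z).
\end{equation}

Now put $\psi^N=N^{-1/2}\sum_{i=1}^N\phi_{1/2+2i}$. For fixed $N$, the measures $|\psi^N|^2dg$ converge to the positive measure
$$\nu_N=\sum_{|k|<2N}\left(1-\frac{|k|}{2N}\right)\beta_k.$$
Each $\nu_N$ projects to $\beta_0$ on $M$. As $N\to\infty$ they therefore converge to a positive measure $\nu$ with the same projection, and $\nu(f)=\sum_k\beta_k(f)$ for $K$-finite $f$. Summing (\ref{invariance}) gives $\nu((R+L)f)=0$, so $\nu$ is $A$-invariant. Its mass is given by (\ref{mass}).

Finally, by Lemma~\ref{eigen} and (\ref{local}), the $L^2$ norm of $T_k\psi^N-\lambda_k(p,r')\psi^N$ on a fixed compact set is
$$\ll_N|\lambda_k(p,r'')-\lambda_k(p,r')|\ll_{p,k}|\delta|\to0.$$
So we may take $\psi=\psi^N$, with $N\to\infty$ sufficiently slowly along our sequence.
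\end{proof}

\subsection{Recurrence}

Let $p=5$, and let $\Gamma^{(p)}=\Delta\cap SL(2,\Z[1/p])$. Then
$$X=\Gamma^{(p)}\backslash\big(SL(2,\R)\times SL(2,\Q_p)\big)/SL(2,\Z_p).$$
The leaf through $\Gamma g$ consists of the points $\Gamma\eta g$ with $\eta\in\Gamma\backslash\Gamma^{(p)}$. A measure is {\bf recurrent} if, for every Borel set $B$ and almost every $\Gamma g\in B$, we have $\Gamma\eta g\in B$ for infinitely many of these $\eta$.

\begin{Proposition}\label{recurrence}
The measure $\nu$ is recurrent.
\end{Proposition}

\begin{proof}
Put $S_if(g)=\sum_{\den\eta=p^i}f(\eta g)$, summed over $\Gamma\backslash\Delta$. This operator is symmetric for Haar measure. By Lemma~\ref{kernel} and Cauchy--Schwarz,
$$|T_k\psi|\ll\sum_{i\le k}p^{i-k}\big(S_i|\psi|^2\big)^{1/2}.$$
Squaring and summing gives $\sum_{k\le n}|T_k\psi|^2\ll\sum_{i\le n}S_i|\psi|^2$. Lemma~\ref{kernel} also gives $\sum_{k\le n}\lambda_k^2\gg n$. We integrate against a non-negative $f\in C_c(X)$ and pass to the limit using (\ref{joint}). The result is
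$$n\,\nu(f)\ll\nu\Big(\sum_{i\le n}S_if\Big),$$
uniformly in $n$ and $f$. This extends to indicator functions of Borel sets.

Suppose that $\nu$ is not recurrent. Then there are an integer $n_0$ and a set $B'$ of positive measure such that the leaf through any point of $B'$ meets $B'$ only within distance $n_0$ of that point. The function $\sum_{i\ge0}S_i1_{B'}$ is then bounded by the size of a ball of radius $n_0$. Hence $n\,\nu(B')$ is bounded as $n\to\infty$, a contradiction.
\end{proof}

\subsection{Entropy}

Define tubes in $SL(2,\R)$ by
$$B(\epsilon)=\left\{\begin{pmatrix}e^{t}&0\\0&e^{-t}\end{pmatrix}\begin{pmatrix}1&u\\0&1\end{pmatrix}\begin{pmatrix}1&0\\v&1\end{pmatrix}:\ |t|<1,\ |u|,|v|<\epsilon\right\}.$$

\begin{Proposition}\label{entropy}
Uniformly for $g$ in any compact set, $\nu(\Gamma gB(\epsilon))\ll\epsilon^{1/11}$.
\end{Proposition}

\begin{proof}
Let $\epsilon$ be small, and write $B=B(\epsilon)$ and $P=\epsilon^{-1/10}$. Let $\mathcal P$ be the set of primes $p\equiv1\pmod4$ in $(P,2P]$, and put $J=|\mathcal P|\gg P/\log P$. For each $p\in\mathcal P$, Lemma~\ref{kernel} provides $k_p\in\{1,2\}$ with $|\lambda_{k_p}(p,r')|\ge2/5$. Passing to a subsequence, we may keep these choices fixed. Define functions on $\Gamma\backslash\Delta/\Gamma$ by
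$$w_p(\eta)=p^{-k_p}1_{\den\eta\mid p^{k_p}},\qquad w=\sum_{p\in\mathcal P}w_p.$$
By Lemma~\ref{kernel} and (\ref{joint}), up to an error that tends to $0$ in $L^2_{loc}$,
\begin{equation}\label{amplify}
J|\psi(h)|\ll\sum_{\eta\in\Gamma\backslash\Delta}w(\eta)|\psi(\eta h)|.
\end{equation}

Let $F=|\psi|1_{gB}$, a function on $SL(2,\R)$, and let
$$\Theta(h)=\sum_{\eta\in\Delta}w(\eta)F(\eta^{-1}h).$$
This is a function on $X$, supported in a compact set $\Omega$ that does not vary along our sequence. Multiply (\ref{amplify}) by $F$, integrate, and fold the right side onto $X$. This gives
\begin{equation}\label{folded}
J\|F\|^2\ll\|\psi\|_{L^2(\Omega)}\|\Theta\|+o(1)\|F\|.
\end{equation}
Unfolding $\|\Theta\|^2$ and applying Cauchy--Schwarz, we get
$$\|\Theta\|^2\ll\|F\|^2\sum_{\gamma\in\Delta\cap gBB^{-1}g^{-1}}\ \sum_{p,q\in\mathcal P}w_{p,q}(\gamma),$$
where $w_{p,q}(\gamma)=\sum_{\eta\in\Gamma\backslash\Delta}w_p(\eta)w_q(\eta\gamma^{-1})$. This function vanishes unless $\den\gamma$ divides $p^2q^2$. If $p\ne q$, at most one $\eta$ contributes, so $w_{p,q}\le1/(pq)$. If $p=q$, then $w_{p,p}\le\sum_\eta w_p(\eta)^2\ll1$.

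We claim that for each divisor $d$ of $p^2q^2$ there are $O(1)$ elements $\gamma\in\Delta\cap gBB^{-1}g^{-1}$ with $\den\gamma=d$. Note that $d\le16P^4$, and that each such $\gamma$ is within $O(\epsilon)$ of $gag^{-1}$ for a bounded positive diagonal matrix $a$. For two of them, $\gamma\gamma'-\gamma'\gamma$ has size $O(\epsilon)$ and denominator $O(P^8)$, so it vanishes. If $\gamma$ has a repeated eigenvalue, then its trace is $2$. In that case $\gamma-I=O(\sqrt\epsilon)$, which forces $\gamma=I$.

Thus all these elements lie in a single subalgebra of $M_2(\Q)$ that is a quadratic field or $\Q\times\Q$. In it, $d\gamma$ is an integral element of norm $d^2$, and both of its eigenvalues are $\asymp d$. The maximal order has at most $25$ ideals of norm $d^2$. Each of them has $O(1)$ such generators, since the ratio of two is a unit with bounded conjugates. This proves the claim.

It follows that $\|\Theta\|^2\ll(J+J^2/P^2)\|F\|^2\ll J\|F\|^2$. Since $\limsup\|\psi\|_{L^2(\Omega)}^2\le\mathfrak m$, inequality (\ref{folded}) yields $\limsup\|F\|^2\ll\mathfrak m/J$. As $B$ is open,
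$$\nu(\Gamma gB)\ll\mathfrak m/J\ll\epsilon^{1/11}.\qedhere$$
\end{proof}

\vspace{.1in}

{\em Completion of the proof of Theorems~\ref{QUE} and \ref{offdiag}:} We use two known results.

The first is the entropy criterion of \cite{BL}, in the form used in \cite{Lin}. Suppose that a finite $A$-invariant measure gives the tubes $\Gamma gB(\epsilon)$ mass $O(\epsilon^h)$, for a fixed $h>0$ and locally uniformly in $g$. Then almost all of its ergodic components have positive entropy.

The second is Lindenstrauss's theorem \cite[Theorem 1.1]{Lin}. Suppose that an $A$-invariant probability measure on $X$ is recurrent, and that almost all of its ergodic components have positive entropy. Then it is a combination of algebraic measures invariant under $SL(2,\R)$. On our space $X$, this means that it is Haar measure.

Propositions~\ref{lift}, \ref{recurrence} and \ref{entropy} therefore give $\nu=\mathfrak m\,dg/2\pi$; this is trivially true if $\mathfrak m=0$. Taking $K$-Fourier components,
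$$\phi_\ell\overline{\phi_m}\,dg\longrightarrow\delta_{\ell,m}\big(|c'|^2+|c''|^2+2Re(c'\overline{c''}\kappa)\big)\frac{dg}{2\pi}.$$
This holds for all $c',c''$. Comparing the coefficients of $c'\overline{c''}$, we find
$$\tau^{-1}E_\ell(r')\overline{E_m(r'')}\,dg\longrightarrow\delta_{\ell,m}\,\kappa\,\frac{dg}{2\pi}.$$
Every sequence with $r',r''=r+o(1)$ thus has a subsequence along which Theorem~\ref{offdiag} holds. This proves the theorem, with the stated uniformity.

Theorem~\ref{QUE} is the case $\ell=m=\frac12$ and $r'=r''=r$. Conjecture~\ref{conj} follows by approximating the indicator functions of $A$ and $B$ from above and below. $\Box$

\section{Moments at the Large Sieve Threshold}

In this section we prove Theorem~\ref{moment}. We apply Theorem~\ref{offdiag} to a vector whose Whittaker function comes from a single stationary point.

Let $u\in C_c^\infty((-\frac12,\frac12))$, and let $k_x$ be the $\tilde K$-component of $\mathbf w\n(x)$. Define a smooth function $\Psi$ on $\tilde K$, with the central character of the $E_\ell$, by $\Psi(k_x)=(1+x^2)^{1/2}u(x)$. Its Fourier coefficients $\Psi_\ell$ decay rapidly, and
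$$\sum_\ell|\Psi_\ell|^2=\frac1\pi\|u\|_2^2.$$
Put $E^u=\sum_\ell\Psi_\ell E_\ell(r)$. By Theorem~\ref{offdiag}, (\ref{local}) and dominated convergence,
\begin{equation}\label{smooth}
\tau^{-1}\int_Xf|E^u|^2dg\longrightarrow\frac{\|u\|_2^2}{2\pi^2}\int_Xf\,dg\qquad(f\in C_c(X)).
\end{equation}

The integral in (\ref{Jacquet}), continued by integration by parts, depends continuously on the smooth vector. So for $n\neq0$ and $k$ near the identity, the $n$-th Fourier coefficient of $E^u$ at $\av(y)k$ is $D_r(n)y^{\frac12-ir}I_n$, where
$$I_n=\int_\R u_k(x)\,e^{-ir\log(1+x^2)}e(-nyx)\,dx,\qquad u_k(x)=\frac{\Psi(k_xk)}{\sqrt{1+x^2}}.$$
The function $u_k$ is supported in $(-\frac23,\frac23)$ and tends to $u$ as $k\to1$.

Put $G(x)=2x/(1+x^2)$, so that $G'>0$ on $(-1,1)$. For $v\in\R$, define $x_v\in(-1,1)$ by $G(x_v)=-2\pi vy$, and set
$$Z(v;y,k)=\frac{2\pi y\,|u_k(x_v)|^2}{G'(x_v)}\,e(qyx_v),$$
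with $Z=0$ if there is no such $x_v$. The phase in $I_n$ is stationary at $x_{n/r}$. The derivative of its critical value with respect to $n$ is $-2\pi yx_{n/r}$. Stationary phase therefore gives, locally uniformly in $y$,
\begin{equation}\label{stationary}
y\,I_n\overline{I_{n+q}}=r^{-1}Z(n/r;y,k)+O\big(r^{-2}(1+|n|/r)^{-3}\big).
\end{equation}

To control the error we use Heath-Brown's bound \cite[Theorem 2]{HB}: the sum of $|L(\frac12+it,\chi)|^4$ over real primitive characters of conductor at most $x$ is $O((x(1+|t|))^{1+\epsilon})$. With (\ref{DL}), Cauchy--Schwarz and the bound $1/\zeta(1+4ir)\ll\log r$, this gives
\begin{equation}\label{crude}
\sum_{0<|n|\le x}|D_r(n)|^2\ll x^{1+\epsilon}r^{1/2+\epsilon}.
\end{equation}

Now let $\rho(y,k)\ge0$ be a smooth function supported near $(y_0,1)$, with $\int\rho\,y^{-2}dydk=1$. Here $dk$ is the probability measure on $K/\{\pm1\}$. Take $f$ in (\ref{smooth}) to be the Poincar\'e series formed from
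$$\n(x)\av(y)k\mapsto e(qx)\rho(y,k).$$
Then $\int f\,dg=\delta_{q,0}$, and the left side of (\ref{smooth}) unfolds to a sum over pairs of Fourier coefficients with indices $n$ and $n+q$. The constant term of $E^u$ is bounded. So the terms $n=0$ and $n=-q$ contribute $O(\sqrt\tau)$ to the integral, by Cauchy--Schwarz and (\ref{local}). By (\ref{crude}), the errors in (\ref{stationary}) contribute $O(r^{-1/2+\epsilon})$. Hence
\begin{equation}\label{weighted}
\frac1{r\tau}\sum_{n\ne0,-q}D_r(n)\overline{D_r(n+q)}\,Z_\rho(n/r)\longrightarrow\delta_{q,0}\frac{\|u\|_2^2}{2\pi^2},
\end{equation}
where $Z_\rho(v)=\int Z(v;y,k)\rho(y,k)\,y^{-2}dydk$.

First take $q=0$, with $u=1$ near the origin and $y_0$ small. By positivity,
$$\sum_{0<|n|\le cr}|D_r(n)|^2\ll_cr\tau\qquad\text{for every fixed }c.$$
For any $q$, we may therefore pass to uniform limits of weights with a common compact support. Shrinking the support of $\rho$ shows that (\ref{weighted}) holds with $Z(\cdot\,;y_0,1)$ in place of $Z_\rho$. When $q=0$, a change of variables gives $\int Z(v;y_0,1)dv=\|u\|_2^2$.

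Finally, for $y_0$ small enough, any given $W\in C_c(\R)$ is a uniform limit of linear combinations of the functions $Z(\cdot\,;y_0,1)$, as $u$ varies. Since $\tau=4\log r$, Theorem~\ref{moment} follows. $\Box$

\vspace{.2in}

We close by comparing thresholds with \cite{Br}. Corollary~\ref{quasimodes} shows that a superposition with $h_j\ge0$ and $\int h_j=1$, over a window of width $o(1/\log r)$, has the same limit as a single Eisenstein series. Wider windows of width $o(1)$ still equidistribute, but they may lose mass. These are the thresholds found by Brooks in weight $0$. The difference lies in the length of time the waves spend on the surface, which is $2\log r$ there and $4\log r$ here.

Our method gives no rate of convergence, and it does not prove the subconvex bound asked for in \cite{PRR}. Nor have we been able to restrict the sum in Theorem~\ref{moment} to fundamental discriminants, which would require better control of the terms with a large square factor.

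\end{document}
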